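\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Strong convergence rates and stationary solutions for stochastic Kuramoto--Sivashinsky equations in the infinite-volume limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We study the Kuramoto--Sivashinsky equation driven by the spatial derivative of space-time white noise, on tori of arbitrary length and on the real line. We prove that the equation on the line is globally well posed and that the periodic solutions approach its solution faster than exponentially in the length. We show that an explicit full-discrete scheme converges in all moments with the optimal order $1/2$, with an error constant that does not depend on the length and that remains valid on the line. We also bound the time-averaged energy density independently of the length and of the time horizon, and deduce that the equation on the line has a space-time stationary solution. The proofs rest on two weighted energy inequalities, one with a weight that follows the noise and one with a weight that follows the solution.
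\end{abstract}

\section{Introduction}

Moment bounds alone do not give strong convergence rates when the drift of an equation is not globally monotone. Two solutions separate at a rate that depends on their size, and the exponential of this rate has to be integrable. For the stochastic Kuramoto--Sivashinsky (K-S) equation
\begin{equation}\label{ks}
\partial_t u=-\partial_x^4u-\partial_x^2u-\tfrac12\partial_x(u^2)+\sigma\,\partial_x\dot W,
\end{equation}
with space-time white noise $\dot W$, there are two obstacles. First, the noise is too rough for It\^o's formula for the energy. Second, the equation matters on long domains. It has unstable modes only if the period $L$ exceeds $2\pi$, and the conjecture that it belongs to the Kardar--Parisi--Zhang (KPZ) class concerns $L\to\infty$; see \cite{Yakhot,GWC}. In this limit every global norm of the solution diverges, and neither a maximum principle nor a damping nonlinearity gives local control. This article provides local a priori bounds that do not depend on $L$. We use them to construct the infinite-volume dynamics, to approximate it at the optimal rate, and to construct a steady state.

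We turn to earlier work. Explicit Euler schemes can diverge strongly for superlinear drifts \cite{HJK}, which is the reason for truncating the nonlinearity. Hutzenthaler, Jentzen \& Salimova~\cite{HJS} proved strong convergence of a truncated exponential Euler scheme for \eqref{ks} with $L=1$, without a rate, and \cite{JSW} extended their approach to the stochastic Burgers equation. The route from exponential integrability to strong rates was developed in \cite{HJ}. For the Burgers equation on a bounded interval, strong rates are now known for trace-class noise \cite{HJLP}, for space-time white noise \cite{CuiSun}, and, through the Cole--Hopf transform, for somewhat rougher noise \cite{LeiSu}. Higher rates in probability for Burgers and Cahn--Hilliard equations are obtained in \cite{DGK}. On the line, stationary solutions have been constructed for Burgers equations \cite{BCK,DGR}, which have a comparison principle, and for Ginzburg--Landau equations \cite{EH}, which have a damping nonlinearity. For the K-S equation the published energy bounds deteriorate as $L$ grows, even without noise; see \cite{CEES,BG,GO,Otto,GJO,IKX}. We know of no published strong rate for \eqref{ks}, and of no solution theory or stationary solution for \eqref{ks} on the line.

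To state the results, fix $\sigma>0$ and a white noise $W$ on $(0,\infty)\times\R$. For $L\in[1,\infty)$ let $\T_L=\R/L\Z$, and let $W^L$ be the periodic extension of the restriction of $W$ to $(0,\infty)\times[-L/2,L/2)$. Put $\T_\infty=\R$ and $W^\infty=W$. Functions on $\T_L$ are regarded as periodic functions on $\R$. Let $\A=-\partial_x^4-\partial_x^2$, let $q_t$ be the kernel of $e^{t\A}$ on $\R$, and let $q^L_t$ be its periodization. For a time horizon $T$ we write
\[
I_k=[k,k+1],\qquad A_k(u)=\sup\nolimits_{t\le T}\|u(t)\|_{L^2(I_k)},\qquad k\in\Z .
\]
We call $u$ \emph{tempered} if $\sup_k(1+|k|)^{-3/5}A_k(u)<\infty$ for every $T$. A \emph{solution} on $\T_L$ is an adapted, continuous, and tempered random field on $[0,\infty)\times\T_L$ with
\begin{equation}\label{mild}
\begin{split}
u(t)&=q_t*u_0-\frac12\int_0^t\partial_xq_{t-s}*u(s)^2\,ds+O^L(t),\\
O^L(t,x)&=\sigma\int_0^t\!\!\int_{\T_L}\partial_xq^L_{t-s}(x-y)\,W^L(ds,dy).
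\end{split}
\end{equation}
Let $\mathcal D_L(B)$ be the set of functions on $\T_L$ whose supremum norm and $\frac12$-H\"older seminorm are at most $B$.

The scheme is the following. Let $\theta\in(0,1/8)$, $h\in\{1,\frac12,\frac13,\dots\}$, $\tau=\theta h^4$, $t_n=n\tau$, and $x_j=jh$, and assume that $L\in h\N\cup\{\infty\}$. Let $\Delta_h$ be the three-point Laplacian, and let $D^0$ and $D^-$ be the central and the backward difference quotient. Put $U^0_j=u_0(x_j)$ and
\begin{equation}\label{scheme}
\begin{gathered}
U^{n+1}=U^n-\tau(\Delta_h^2+\Delta_h)U^n-\tau D^0f_h(U^n)+\sigma h^{-1}D^-w^n,\\
f_h(v)=\tfrac12\min\{v^2,h^{-1}\},\qquad w^n_j=W^L\big([t_n,t_{n+1})\times[x_j,x_{j+1})\big).
\end{gathered}
\end{equation}
The flux is truncated point by point. A truncation through a global norm, as in \cite{HJS}, would switch the nonlinearity off on long domains.

\begin{theorem}\label{thm1}
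Let $T,B,m\in(0,\infty)$, $p\in[2,\infty)$, and $\theta\in(0,1/8)$. There exist $c,C\in(0,\infty)$, depending only on these numbers and on $\sigma$, such that for all $L\in[1,\infty]$ and $u_0\in\mathcal D_L(B)$ the following holds.
\begin{enumerate}[(i)]
\item There is a unique solution $u^L$ on $\T_L$ with initial value $u_0$, and for all $k\in\Z$, $r>0$,
\[
\P\big(A_k(u^L)>r\big)\le C\exp(-c\,r^{7/4}).
\]
\item If $L<\infty$ and the initial value of $u^\infty$ lies in $\mathcal D_\infty(B)$ and equals $u_0$ on $[-L/4,L/4]$, then
\[
\big\|\sup\nolimits_{[0,T]\times[0,1]}|u^L-u^\infty|\big\|_{L^p(\P)}\le Ce^{-mL}.
\]
\item For every mesh size $h$ as above,
\[
\sup\nolimits_{t_n\le T}\sup\nolimits_{j\in\Z}\|U^n_j-u^L(t_n,x_j)\|_{L^p(\P)}\le Ch^{1/2}.
\]
\item If $h\le c$ and $0<t_n\le T$, then every measurable function $Y$ of the increments $(w^l_i)_{l,i}$ satisfies $\|Y-u^L(t_n,x_j)\|_{L^2(\P)}\ge c\,h^{1/2}$ for all $j\in\Z$.
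\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
There exists $C\in(0,\infty)$, depending only on $\sigma$, such that the following holds.
\begin{enumerate}[(i)]
\item Let $L\in[1,\infty)$, and let $u_0$ be the derivative of a function $H_0\in C^1(\T_L)$. Then for all $T>0$,
\[
\frac1L\int_0^T\!\!\int_{\T_L}\E\big[u^L(t,x)^2\big]\,dx\,dt\le C\big(1+T+\|u_0\|_\infty^2+\|H_0\|_\infty\big).
\]
\item On some filtered probability space there is a solution $u$ of \eqref{ks} on $\R$, with a random initial value, whose law is invariant under translations in space and time and which satisfies $\E[u(t,x)]=0$ and $\E[u(t,x)^2]\le C$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm1}, the solution on the line can be computed at a point with strong error $\varepsilon$ from a grid of mesh size of order $\varepsilon^2$ on a torus of length of order $\log(1/\varepsilon)$. The constants in Theorem~\ref{thm1} depend on $T$. We do not prove uniqueness of the stationary law or KPZ scaling.

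The main ideas are as follows. Solutions separate locally at a rate of order $A_k^{8/5}$, so we need a tail exponent larger than $8/5$. We subtract an Ornstein--Uhlenbeck process with a large damping $K^4$ and estimate the energy with a weight that decays like $|x/R|^{-\mu}$. For $\mu\le2$ the cubic energy flux is controlled by the same weighted energy. We let $\mu$ increase in time, at a random speed, to absorb the growth of the noise at infinity. With $R$ of order $K^4$, the local norm is of order $K^4$ outside an event of probability $e^{-cK^7}$. This gives the exponent $7/4>8/5$. For Theorem~\ref{thm2} we use that the energy density is twice the speed at which the primitive of $u$ decreases. We weight the energy by a negative power of the distance from this primitive to a random barrier. The Burgers term then produces a quartic damping, and the barrier is never reached.

Several of these devices have precedents. The tunable damping goes back at least to \cite{CF}, and noise-dependent coercivity combined with Gaussian integrability is the method of \cite{HJS}. Weights that close a cubic flux are used by Zelik~\cite{Zelik}, and time-dependent weights by Hairer \& Labb\'e~\cite{HL}. Giacomelli \& Otto~\cite{GO} obtain a quartic term by testing the energy identity with the primitive of $u$. Lemma~\ref{greedy} is a variant of the bounds for greedy lattice animals in \cite{CGGK}.

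Section~\ref{s2} contains the two deterministic a priori bounds. Section~\ref{s3} gives a pathwise stability estimate, and Section~\ref{s4} the moment bounds that turn pathwise estimates into strong ones. Section~\ref{s5} applies these results to \eqref{ks} and proves Theorems~\ref{thm1} and~\ref{thm2}.

\subsection{Notation}

We write $\|\cdot\|_p$ for the norm of $L^p(\P)$. The constants $c,C$ may change from line to line. They never depend on $L$, $h$, $K$, $R$, or on a position in space. A shift of the contour in the Fourier integral shows that for all $i\in\N_0$, $m>0$, and $t\in(0,T]$,
\begin{equation}\label{q}
|\partial_x^iq_t(x)|\le Ct^{-(1+i)/4}\exp\big(-m|x|/t^{1/4}\big).
\end{equation}
In particular, for $x\in I_j$,
\begin{equation}\label{qloc}
t^{3/8}\|\partial_xq_t(x-\cdot)\|_{L^2(I_k)}+t^{1/2}\|\partial_xq_t(x-\cdot)\|_{L^\infty(I_k)}\le Ce^{-m|j-k|}.
\end{equation}
Since $L\ge1$, the bounds on $L^r(\R)$-norms that follow from an estimate of the form \eqref{q} also hold for the $L^r(\T_L)$-norms of the periodized kernels.

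\section{A priori bounds}\label{s2}

In this section $L$ is finite and everything is deterministic. Proposition~\ref{energy} leads to Theorem~\ref{thm1}, and Proposition~\ref{barrier} leads to Theorem~\ref{thm2}. In both results $v$ is a continuous mild solution of a parabolic equation whose source lies in $L^2(0,T;H^{-2})$. Hence $v\in L^2(0,T;H^2)\cap H^1(0,T;H^{-2})$. The energies below are therefore absolutely continuous in time, and the chain rule applies to them.

\subsection{Weighted energy bounds}

For $R\ge1$ define on $\T_L$
\begin{equation}\label{Theta}
\Theta(x)=\Big(1+\frac{L^2}{\pi^2R^2}\sin^2\frac{\pi x}{L}\Big)^{1/2},\qquad \ell=1+\log\Theta .
\end{equation}
Then $|\ell'|\le(R\Theta)^{-1}$ and $|\ell''|\le3$. Moreover, $\Theta(x)\le1+|x|/R$ for all $x$, and $\Theta(x)\ge c(1+|x|/R)$ for $|x|\le L/2$. In particular, $\int_{\T_L}\Theta^{-3/2}\le CR$.

\begin{prop}\label{energy}
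For every $T>0$ there exist $\delta,C\in(0,\infty)$ with the following property. Let $L,R\in[1,\infty)$, let $Z$, $z=Z_x$, and $y$ be continuous on $[0,T]\times\T_L$, and let $v$ solve
\[
v_t=\A v-\tfrac12\big((v+z)^2\big)_x+y-y_{xx}.
\]
Put $a(t)=\sup_x\ell(x)^{-1/2}|Z(t,x)|$ and
\[
J=\int_{\T_L}\Theta^{-3/2}v(0)^2+\int_0^T\!\!\int_{\T_L}\Theta^{-3/2}(z^4+y^2).
\]
If $\int_0^Ta^2\le\delta$ and $J\le\delta R^2$, then $\sup_{t\le T}\int_{\T_L}\Theta^{-2}v(t)^2\le CJ$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{energy}]
Let $\mu(t)=\frac32+C_1\int_0^ta^2$ and $\varphi=e^{-\mu\ell}$, where $C_1$ is fixed below and $\delta\le1/(2C_1)$. Then $\mu\in[\frac32,2]$, and with absolute constants
\[
|\varphi_x|+|\varphi_{xx}|\le C\varphi,\qquad |\varphi_x|\le CR^{-1}\varphi^{3/2}.
\]
The second bound uses $\Theta^{-1}\le\Theta^{-\mu/2}$. Put $E=\int\varphi v^2$ and $D=\int\varphi v_{xx}^2$. Integration by parts gives
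\begin{align*}
\tfrac12E'+\tfrac12\mu'\!\int\ell\varphi v^2={}&-\int(\varphi v)_{xx}(v_{xx}+v)+\tfrac13\int\varphi_xv^3-\int Z\,\big((\varphi v)_xv\big)_x\\
&+\tfrac12\int(\varphi v)_xz^2+\int y\,\big(\varphi v-(\varphi v)_{xx}\big).
\end{align*}
Both weights $\chi=\varphi$ and $\chi=\ell^{1/2}\varphi$ satisfy $|\chi_x|\le C\chi$. One more integration by parts therefore shows that
\[
\int\chi v_x^2\le C\int\chi\big(|v||v_{xx}|+v^2\big).
\]
With $\chi=\varphi$, we see that the first, fourth, and fifth terms together are at most $-\frac12D+CE+C\int\varphi(z^4+y^2)$. With $\chi=\ell^{1/2}\varphi$, we see that the third term is at most
\[
Ca\int\ell^{1/2}\varphi\big(|v||v_{xx}|+v^2\big)\le\tfrac14D+CE+Ca^2\int\ell\varphi v^2 .
\]
We choose $C_1$ so that the last summand is absorbed by the term with $\mu'$.

For the flux let $w=\varphi^{1/2}v$, so that $\|w\|_{H^2}^2\le C(D+E)$. The inequality $\|w\|_\infty\le C\|w\|_{L^2}^{3/4}\|w\|_{H^2}^{1/4}$ holds uniformly in $L\ge1$. It yields
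\[
\Big|\int\varphi_xv^3\Big|\le CR^{-1}\!\int|w|^3\le CR^{-1}E^{11/8}(D+E)^{1/8}\le\tfrac14(D+E)+CE\,(E/R^2)^{4/7}.
\]
As long as $E\le R^2$ we thus have $E'\le CE+C\int\Theta^{-3/2}(z^4+y^2)$, and hence $E\le CJ\le C\delta R^2$. If $\delta$ is small, $E$ never reaches $R^2$. The claim follows because $\varphi\ge e^{-2}\Theta^{-2}$.
\end{proof}

\subsection{A lower barrier for the primitive}

\begin{prop}\label{barrier}
There exists an absolute constant $C_*$ with the following property. Let $L\in[1,\infty)$, let $g$, $g_x$, $z$, and $f$ be continuous on $[0,\infty)\times\T_L$, and assume that
\[
g_t=\A g-\tfrac12(g_x+z)^2+f .
\]
Let $\beta$ be locally Lipschitz on $[0,\infty)\times\T_L$, with $g(0)+\beta(0)\ge C_*(1+\|g_x(0)\|_\infty^2)$ and, almost everywhere,
\[
|\beta_x|\le1,\qquad|\beta_{xx}|\le2,\qquad\beta_t\ge C_*(1+|z|+|f|)^{36}.
\]
Then $g+\beta\ge0$ on $[0,\infty)\times\T_L$.
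\end{prop}

\begin{proof}[Proof of Proposition~\ref{barrier}]
Let $v=g_x$ and $r=1+|z|+|f|$. For $x_0\in\R$ put
\[
\psi(x)=\big(1+(x-x_0)^2\big)^{1/2},\qquad s=g+\beta+\psi,\qquad e=s_x-v,
\]
so that $|e|\le2$ and $|e_x|\le3$. Let $\varepsilon\in(0,\frac13]$ and $M\ge4$ be constants to be chosen. The constants $C$ in this proof do not depend on them. While $g+\beta>-1$ define
\[
\cN=\cN_{x_0}(t)=\int_\R s^{-5/2}(v^2+M)\,dx .
\]
All integrals in this proof are over $\R$. They converge because $v$ is periodic and $s$ grows linearly. In Steps 1 and 2 we consider times at which $\cN_{x_0}\le\varepsilon$ for all $x_0$.

\emph{Step 1: a lower bound for $s$.} Since $|s_x|\le|v|+2\le\frac32M^{-1/2}(v^2+M)$, we have
\[
s(x_0)^{-3/2}\le\tfrac32\int s^{-5/2}|s_x|\le3\varepsilon M^{-1/2}\le M^{-1/2}.
\]
Put $F=M^{1/3}$. As $x_0$ is arbitrary, we obtain $g+\beta\ge F-1$ everywhere. Consequently
\begin{equation}\label{floor}
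s\ge F-1+\psi\ge F,\qquad I:=\int s^{-5/4}\le8(F-1)^{-1/4}.
\end{equation}

\emph{Step 2: a differential inequality.} We use the abbreviations
\begin{gather*}
D=\int s^{-5/2}v_{xx}^2,\qquad Q=\int s^{-7/2}v^4,\qquad S=\int s^{-13/2}v^6,\\
X=\int s^{-5/2}v_x^2,\qquad Y=\int s^{-9/2}v^2v_x^2,\\
\Pi=\int s^{-5/2}r^2(v^2+r^2)+\int s^{-7/2}\big(r|v|^3+Mv^2+r^4+M^3\big).
\end{gather*}
Differentiation gives
\[
\cN'=\int Gg_t-\tfrac52\int s^{-7/2}(v^2+M)\beta_t,\qquad G=-2s^{-5/2}v_x+\tfrac52s^{-7/2}(v^2+2ev-M).
\]
We insert $g_t=-\frac12v^2-v_{xxx}-v_x-(zv+\frac12z^2-f)$. Since $\int s^{-5/2}v^2v_x=\frac56\int s^{-7/2}(v+e)v^3$, the first summand contributes
\[
-\tfrac12\int Gv^2\le\big(\tfrac56-\tfrac54\big)Q+C\Pi=-\tfrac5{12}Q+C\Pi .
\]
For the second summand observe that
\[
|G_x+2s^{-5/2}v_{xx}|\le Cs^{-7/2}\big((|v|+1)|v_x|+|v|\big)+Cs^{-9/2}\big(|v|^3+M^{3/2}\big).
\]
Hence $\int G_xv_{xx}\le-D+C(X+Y+S+\Pi)$. By Young's inequality the last two summands contribute at most $C(X+\Pi+Q/F)$. Altogether,
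\begin{equation}\label{Gg}
\int Gg_t\le-D-\tfrac5{12}Q+C\big(X+Y+S+\Pi+Q/F\big).
\end{equation}

We estimate the error terms in turn. Integration by parts gives
\begin{align*}
X&=-\int s^{-5/2}vv_{xx}+\tfrac52\int s^{-7/2}(v+e)vv_x,\\
Y&=-\tfrac13\int s^{-9/2}v^3v_{xx}+\tfrac32\int s^{-11/2}(v+e)v^3v_x .
\end{align*}
So for every $\eta>0$,
\begin{equation}\label{XY}
X\le\eta D+C_\eta\Pi+CQ/F,\qquad Y\le\eta D+C_\eta S+CQ/F .
\end{equation}
The function $v/s$ vanishes at infinity. By the Cauchy--Schwarz inequality,
\[
\|v/s\|_\infty^4\le4\int s^{-4}|v|^3|v_x|+4\int s^{-5}v^4(|v|+2)\le4\sqrt{YQ}+4\sqrt{SQ}+8Q .
\]
Therefore
\begin{equation}\label{S}
S\le\cN\,\|v/s\|_\infty^4\le C\varepsilon\,(Y+S+Q).
\end{equation}
Finally, $s^{-3/2}r^4\le s^{-5/4}+s^{-7/2}r^{36}$, as one sees from the two cases $s\ge r^{16}$ and $s<r^{16}$. Young's inequality thus yields, for every $\eta'>0$,
\begin{equation}\label{Pi}
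\Pi\le\eta'Q+C_{\eta'}\int s^{-3/2}r^4+C_{\eta'}\int s^{-7/2}M^3\le\eta'Q+C_{\eta'}\Big(I+\int s^{-7/2}(r^{36}+M^3)\Big).
\end{equation}

We choose first $\eta$, then $\varepsilon$ and $\eta'$ small. Then \eqref{Gg}--\eqref{Pi} give an absolute constant $C_2$ such that, for all large $M$,
\[
\cN'\le-\tfrac14Q+C_2I+\int s^{-7/2}\big(C_2(r^{36}+M^3)-M\beta_t\big).
\]
If $C_*\ge C_2(1+M^3)+M$, the last integrand is at most $-M^2s^{-7/2}$. Moreover, $\cN^2\le I\int s^{-7/2}(v^2+M)^2$ by the Cauchy--Schwarz inequality and $s\ge1$. Hence
\[
\cN'\le-\frac{\cN^2}{8I}+C_2I .
\]
By \eqref{floor} we can fix $M$ so large that the right-hand side is negative whenever $\cN\ge\varepsilon/2$.

\emph{Step 3: conclusion.} At time $0$ we have $\cN\le C(\|v(0)\|_\infty^2+M)\big(C_*(1+\|v(0)\|_\infty^2)\big)^{-3/2}$. This is at most $\varepsilon/2$ if $C_*$ is large. The function $\cN_{x_0}(t)$ is jointly continuous and periodic in $x_0$, and by Step 1 it stays well defined as long as it is at most $\varepsilon$. Suppose that $\sup_{x_0}\cN_{x_0}$ reaches $\varepsilon$ for the first time at $t_*$, at the point $x_0$. By Step 2, $\cN_{x_0}$ decreases on an interval that ends at $t_*$, which is impossible. So Step 1 applies at all times and gives $g+\beta\ge F-1\ge0$.
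\end{proof}

\section{Pathwise stability}\label{s3}

\subsection{Setting}\label{s31}

Let $T,m,C_0\in(0,\infty)$, and let $(A_k)$, $(b_k)$, $(\vartheta_k)$ be nonnegative sequences indexed by $\Z$ with $|\vartheta_j-\vartheta_k|\le m|j-k|$. Let $y_k\colon[0,T]\to[0,\infty)$ be measurable functions with $\sup_{k,t}e^{-\vartheta_k}y_k(t)<\infty$ and
\begin{equation}\label{volterra}
y_j(t)\le b_j+C_0\sum_{k\in\Z}e^{-(2m+1)|j-k|}A_k\int_0^t(t-s)^{-3/8}y_k(s)\,ds .
\end{equation}
Put
\begin{equation}\label{Gamma}
\Gamma=\sup\nolimits_{k\in\Z}\max\big\{(12C_0A_k)^{8/5}-\vartheta_k/T,\,0\big\}.
\end{equation}

\subsection{A weighted Gronwall inequality}

\begin{lemma}\label{gronwall}
Assume the setting in Section~\ref{s31} and $\Gamma<\infty$. Then for all $j\in\Z$ and $t\in[0,T]$,
\[
y_j(t)\le2e^{2\vartheta_j+\Gamma T}\sup\nolimits_ke^{-\vartheta_k}b_k .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{gronwall}]
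Let $\omega_j(t)=\exp(-\vartheta_j(1+t/T)-\Gamma t)$ and $Y=\sup_{j,t}\omega_j(t)y_j(t)<\infty$. Put $\gamma_k=\Gamma+\vartheta_k/T\ge(12C_0A_k)^{8/5}$. For $s\le t$ we have $\omega_j(t)\le\omega_k(s)e^{2m|j-k|}e^{-\gamma_k(t-s)}$. Since $\int_0^\infty r^{-3/8}e^{-\gamma r}\,dr\le2\gamma^{-5/8}$ and $\sum_ke^{-|k|}\le3$, inequality \eqref{volterra} gives $Y\le\sup_ke^{-\vartheta_k}b_k+Y/2$.
\end{proof}

\begin{cor}\label{stab}
Let $u,\tilde u$ be continuous and tempered. Assume that
\[
u(t)=o(t)-\frac12\int_0^t\partial_xq_{t-s}*u(s)^2\,ds,
\]
and that $\tilde u$ satisfies the same equation with $\tilde o$ in place of $o$. Assume that $b_k=\sup_{[0,T]\times I_k}|o-\tilde o|$ grows at most polynomially. Let $m>0$, $\vartheta_k=m|k|$, and $A_k=A_k(u)+A_k(\tilde u)$. Then there is $C_0=C_0(m,T)$ such that $\Gamma<\infty$ and
\[
\sup\nolimits_{[0,T]\times I_j}|u-\tilde u|\le2e^{2m|j|+\Gamma T}\sup\nolimits_ke^{-m|k|}b_k .
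\]
\end{cor}

\begin{proof}[Proof of Corollary~\ref{stab}]
Let $y_k(t)=\sup_{I_k}|u(t)-\tilde u(t)|$. The $L^\infty$-bound in \eqref{qloc} shows that $\sup_ty_k(t)$ grows at most polynomially. The $L^2$-bound in \eqref{qloc} and the identity $u^2-\tilde u^2=(u+\tilde u)(u-\tilde u)$ give \eqref{volterra}. Finally, $\Gamma$ is finite because $\frac35\cdot\frac85<1$. Now apply Lemma~\ref{gronwall}.
\end{proof}

\section{Strong stability}\label{s4}

Lemma~\ref{moments} bounds the moments of the stability constant in Lemma~\ref{gronwall}. Lemma~\ref{greedy} bounds the expected speed of the barrier to which Proposition~\ref{barrier} will be applied.

\begin{lemma}\label{moments}
Let $\varepsilon>0$, let $\vartheta_k\ge\varepsilon\log(1+|k|)$, and let $A_k,b_k$ be nonnegative random variables. Assume that $\P(A_k>r)\le C_1\exp(-c_1r^{7/4})$ for all $k$ and $r$. Then for every $p\ge2/\varepsilon$ with $p\ge1$, the quantity $\Gamma$ in \eqref{Gamma} satisfies
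\[
\|e^{\Gamma T}\|_p\le C,\qquad\big\|\sup\nolimits_ke^{-\vartheta_k}b_k\big\|_p\le C\sup\nolimits_k\|b_k\|_p,
\]
where $C$ depends only on $\varepsilon,p,T,C_0,c_1,C_1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{moments}]
We have
\[
\E e^{p\Gamma T}\le1+\sum_k(1+|k|)^{-2}\,\E\exp\big(pT(12C_0A_k)^{8/5}\big).
\]
The expectations are bounded because $8/5<7/4$. The second estimate follows in the same way, by replacing a supremum with a sum.
\end{proof}

\begin{lemma}\label{greedy}
Let $V_i(j)$, $i\in\N_0$, $j\in\Z$, be nonnegative random variables with $\E[V_i(j)^4]\le C_1$. Assume that the fields $V_i(\cdot)$ with even $i$ are independent, and likewise those with odd $i$. Then there is $C=C(C_1)$ such that for all $n\in\N$ and $j_n\in\Z$,
\[
\E\sup_{j_0,\dots,j_{n-1}\in\Z}\ \sum_{i=0}^{n-1}\big(V_i(j_i)-|j_{i+1}-j_i|\big)\le Cn .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{greedy}]
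For $k\in\N_0$ and $\iota\in\{0,1\}$ let $\kappa_k=4^{-k-1}$ and
\[
G_{k,\iota}=\sup_{j_0,\dots,j_{n-1}}\Big(\#\{i<n\colon i\equiv\iota \ (\mathrm{mod}\ 2),\ V_i(j_i)>2^k\}-\kappa_k\sum_{i<n}|j_{i+1}-j_i|\Big).
\]
We have $V\le1+\sum_k2^k\mathbf 1_{\{V>2^k\}}$ and $\sum_{k,\iota}2^k\kappa_k=1$. So the supremum in the lemma is at most $n+\sum_{k,\iota}2^kG_{k,\iota}$.

Given a path, retain only the counted sites and the endpoint. By the triangle inequality this does not increase the sum of the jumps. We bound $e^{G_{k,\iota}}$ by the sum over all sets of counted times and all positions at these times. With $p_k=C_116^{-k}$, independence gives
\[
\E e^{G_{k,\iota}}\le\Big(1+e\,p_k\sum_{j\in\Z}e^{-\kappa_k|j|}\Big)^n\le\exp(Cn4^{-k}).
\]
By Jensen's inequality $\E G_{k,\iota}\le Cn4^{-k}$, and the claim follows by summation.
\end{proof}

\section{Stochastic Kuramoto--Sivashinsky equations}\label{s5}

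\subsection{Setting}

We use the notation of the introduction. For finite $L$ and continuous initial values, \eqref{mild} has a unique global solution. This follows in the standard way from a local fixed point argument and the unweighted energy estimate; cf.\ \cite{DE,HJS}. For a smooth function $\chi$ on $[0,\infty)$ let
\[
Z[\chi](t,x)=\sigma\int_0^t\!\!\int_{\T_L}\chi(t-s)\,q^L_{t-s}(x-y)\,W^L(ds,dy).
\]
Then $O^L=\partial_xZ[1]$ and
\begin{equation}\label{Zchi}
\partial_tZ[\chi]=\A Z[\chi]+Z[\chi']+\sigma\chi(0)\dot W^L .
\end{equation}

We use Gaussian concentration in the following form \cite[Theorem~7.1]{Ledoux}. Let $X$ be a centered Gaussian element of a separable Banach space, and let $N$ be a continuous seminorm. Let $\Lambda$ be the supremum of $N$ over the unit ball of the Cameron--Martin space. Then
\begin{equation}\label{borell}
\P\big(N(X)>\E N(X)+\lambda\Lambda\big)\le e^{-\lambda^2/2},\qquad\lambda>0 .
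\end{equation}
For a stochastic convolution, this unit ball is obtained by replacing $\dot W^L$ with the functions of norm at most one in $L^2((0,T)\times\T_L)$.

\subsection{Properties of the stochastic convolution processes}

\begin{lemma}\label{conv}
Let $L\in[1,\infty]$, $p\ge2$, and $m>0$.
\begin{enumerate}[(i)]
\item Let $|\chi(t)|+t|\chi'(t)|\le C_1$, and let $X$ be $Z[\chi]$ or $\partial_xZ[\chi]$. Then for $s,t\le T$,
\[
\|X(t,x)-X(s,y)\|_p\le C\big(|t-s|^{1/8}+|x-y|^{1/2}\big),\qquad\big\|\sup\nolimits_{[0,T]\times I_k}|X|\big\|_p\le C .
\]
If $\chi$ vanishes on $[1,\infty)$, the second bound holds on every $[n,n+1]\times I_k$, with $C$ independent of $n$.
\item If $16\le L\le L'\le\infty$, $L<\infty$, and $|k|\le L/16$, then $\|\sup_{[0,T]\times I_k}|O^L-O^{L'}|\|_p\le Ce^{-mL}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{conv}]
By \eqref{q}, the kernel of $X$ at time $t$ has squared $L^2$-norm at most $Ct^{-3/4}$. Its increment over a distance $d$ in space gains the factor $\min\{1,d^2t^{-1/2}\}$, and its increment over a time $d$ gains the factor $\min\{1,d^2t^{-2}\}$. Integration in $t$ gives $Cd$ and $Cd^{1/4}$, respectively. Gaussianity and Kolmogorov's theorem yield (i).

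In (ii) the two kernels differ only through values of $\partial_xq$ at distances at least $L/4$. By \eqref{q}, $\|O^L(t,x)-O^{L'}(t,x)\|_p$ decays faster than any exponential in $L$. We interpolate this bound with (i) and apply Kolmogorov's theorem again.
\end{proof}

\begin{lemma}\label{gauss}
Let $\delta>0$. There exist $K_0,c,C$ such that for all $L\in[1,\infty)$, $K\ge K_0$, and $R\in[1,K^{32}]$ the following holds. Put $Z=Z[e^{-K^4\cdot}]$, $z=Z_x$, and $y=K^4(1-\partial_x^2)^{-1}z$, and let $a$ be as in Proposition~\ref{energy}. Then, with probability at least $1-Ce^{-cK^7}$,
\[
\int_0^Ta^2\le\delta,\qquad\int_0^T\!\!\int_{\T_L}\Theta^{-3/2}(z^4+y^2)+\sup_{t\le T}\int_{\T_L}\Theta^{-2}z^2\le C(K^4R+K^7).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{gauss}]
We apply \eqref{borell} to four seminorms, with $\lambda$ of order $K^{7/2}$. By \eqref{q} we have $\E Z^2\le CK^{-3}$ and $\E z^2\le CK^{-1}$.

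Let $N_1=\|a\|_{L^2(0,T)}$. Young's convolution inequality gives
\[
\Lambda\le C\int_0^Te^{-K^4t}\,t^{-1/8}\,dt\le CK^{-7/2}.
\]
To bound the mean, fix $t$ and put $\zeta_k=\sup_{I_k}|Z(t)|$. From $\zeta_k^2\le\int_{I_k}(Z^2+2|Zz|)$ we get $\E\zeta_k^2\le CK^{-2}$, and \eqref{borell} then gives $\E\exp(cK^2\zeta_k^2)\le C$. A union bound yields $\E\sup_k\zeta_k^2/\log(2+|k|)\le CK^{-2}$. For $x\in I_k\cap[-L/2,L/2]$ we have $\log(2+|k|)\le C\log(2R)\,\ell(x)$. Hence $\E N_1^2\le CK^{-2}\log(2R)$, which tends to zero as $K\to\infty$. So $\P(N_1^2>\delta)\le e^{-cK^7}$ for large $K$.

Let $N_2=(\iint\Theta^{-3/2}z^4)^{1/4}$. Then $\E N_2^4\le CR$. Young's inequality in space-time gives
\[
\Lambda\le\sigma\|e^{-K^4t}\partial_xq^L_t\|_{L^{4/3}((0,T)\times\T_L)}\le C\Big(\int_0^Te^{-K^4t}\,t^{-5/12}\,dt\Big)^{3/4}\le CK^{-7/4}.
\]
So $N_2^4\le C(R+K^7)$ with the required probability.

Let $N_3=(\iint\Theta^{-3/2}y^2)^{1/2}$. The Fourier multiplier of the kernel of $y$ at time $t$ is bounded by $CK^4e^{-K^4t}|\xi|/(1+\xi^2)$. Hence $\E y^2\le CK^4$, $\E N_3^2\le CK^4R$, and $\Lambda\le C$. So $N_3^2\le C(K^4R+K^7)$ with the required probability.

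Let $N_4=\sup_t(\int\Theta^{-2}z^2)^{1/2}$. Lemma~\ref{conv}(i) holds uniformly in $K$ and gives $\E N_4^2\le CR$. We have $\Lambda\le C$ because $\|\partial_xq_t\|_{L^1}\le Ct^{-1/4}$ is square integrable in $t$. So $N_4^2\le C(R+K^7)$ with the required probability.
\end{proof}

\subsection{Local bounds and the equation on the real line}

\begin{prop}\label{local}
There exist $K_0,c,C$, depending only on $\sigma$ and $T$, with the following property. Let $L\in[1,\infty)$, $K\ge K_0$, and $R\in[1,K^{32}]$. Let $u$ be a solution on $\T_L$ with a possibly random initial value, and put $J=\int_{\T_L}\Theta^{-3/2}u(0)^2+K^4R+K^7$. Outside an event of probability at most $Ce^{-cK^7}$,
\[
J\le cR^2\quad\Longrightarrow\quad\sup_{t\le T}\int_{\T_L}\Theta^{-2}u(t)^2\le CJ .
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{local}]
Let $Z,z,y$ be as in Lemma~\ref{gauss}. By \eqref{Zchi} the field $v=u-z$ solves $v_t=\A v-\frac12((v+z)^2)_x+K^4z$, and $K^4z=y-y_{xx}$. Combine Proposition~\ref{energy} with Lemma~\ref{gauss}.
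\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(i) and (ii)]
First let $L<\infty$. We apply Proposition~\ref{local} with $R=C_3K^4$. Then $J\le CK^4R$, which is at most $cR^2$ if the constant $C_3$ is large. Since $\Theta\le2$ on $I_0$, we obtain $\P(A_0(u^L)>CK^4)\le Ce^{-cK^7}$ for all large $K$. By translation invariance of the noise and of $\mathcal D_L(B)$, this proves the tail bound for all $k$. Together with \eqref{mild}, \eqref{qloc}, and Lemma~\ref{conv}(i), it implies
\begin{equation}\label{sup}
\big\|\sup\nolimits_{[0,T]\times I_k}|u^L|\big\|_p\le C .
\end{equation}

Next let $16\le L\le L'<\infty$, and consider initial values that agree on $[-L/4,L/4]$. We apply Corollary~\ref{stab} to $u^L$ and $u^{L'}$. By Lemma~\ref{conv} and \eqref{q} we have $\|b_k\|_{2p}\le C$ for all $k$, and $\|b_k\|_{2p}\le Ce^{-mL}$ for $|k|\le L/16$. Lemma~\ref{moments} then gives, for every $m>0$,
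\begin{equation}\label{cauchy}
\big\|\sup\nolimits_{[0,T]\times I_j}|u^L-u^{L'}|\big\|_p\le Ce^{2m|j|}\sum_ke^{-m|k|}\|b_k\|_{2p}\le Ce^{2m|j|-mL/16}.
\end{equation}

Now let $u_0\in\mathcal D_\infty(B)$. For $L\in\N$, cut $u_0$ off smoothly between $|x|=L/4$ and $|x|=L/2$ and extend it periodically. These initial values lie in $\mathcal D_L(CB)$. By \eqref{cauchy} the corresponding solutions converge locally uniformly in $L^p(\P)$ to an adapted continuous field $u^\infty$. The tail bound and \eqref{sup} pass to the limit. In particular, $u^\infty$ is tempered by the Borel--Cantelli lemma, and dominated convergence shows that it satisfies \eqref{mild}. Uniqueness is Corollary~\ref{stab} with $b_k=0$.

The proof of \eqref{cauchy} now also applies with $L'=\infty$. Since $m$ is arbitrary, this gives (ii) for $L\ge16$. For $L<16$, (ii) follows from \eqref{sup}.
\end{proof}

We record a consequence. By \eqref{sup} and \eqref{q}, the nonlinear term in \eqref{mild} is Lipschitz continuous in space and $\frac34$-H\"older continuous in time with values in $L^p(\P)$. With Lemma~\ref{conv}(i) we obtain, for all $L\in[1,\infty]$, $u_0\in\mathcal D_L(B)$, and $s,t\le T$,
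\begin{equation}\label{holder}
\|u^L(t,x)-u^L(s,y)\|_p\le C\big(|t-s|^{1/8}+|x-y|^{1/2}\big).
\end{equation}

\subsection{Properties of the scheme}

Let $P=\mathrm{Id}-\tau(\Delta_h^2+\Delta_h)$, and define $p_n$ on $h\Z$ by $(P^nU)_j=h\sum_ip_n(x_j-x_i)U_i$. Then \eqref{scheme} reads $U^n=\Phi^n(U)$, where
\begin{equation}\label{duhamel}
\Phi^n(V)=P^nU^0-\tau\sum_{l<n}P^{n-1-l}D^0f_h(V^l)+\sigma h^{-1}\sum_{l<n}P^{n-1-l}D^-w^l .
\end{equation}
The next lemma is a classical estimate for parabolic difference schemes; cf.\ \cite{Widlund}.

\begin{lemma}\label{kernel}
Let $\nabla\in\{D^0,D^-\}$, $i\in\{0,1\}$, $m>0$, $t_n\le T$, and $x\in h\Z$. Then
\[
|\nabla^ip_n(x)|\le Ct_{n+1}^{-(1+i)/4}\exp\big(-m|x|/t_{n+1}^{1/4}\big).
\]
If moreover $n\ge1$, $t\in[t_n,t_{n+1}]$, and $|y-x|\le h$, then
\[
|\nabla^ip_n(x)-\partial_x^iq_t(y)|\le Ch\,t^{-(2+i)/4}\exp\big(-|y|/t^{1/4}\big).
\]
\end{lemma}

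\begin{proof}[Proof of Lemma~\ref{kernel}]
We have $p_n(x)=(2\pi h)^{-1}\int_{-\pi}^\pi\hat p(\zeta)^ne^{\mathrm i\zeta x/h}\,d\zeta$, where $\hat p=1-\theta(\omega^2-h^2\omega)$ and $\omega=2-2\cos\zeta$. Since $\theta<1/8$, we have $|1-\theta\omega^2|\le1-c\zeta^4$ on $[-\pi,\pi]$. For bounded $\eta\in\R$, Young's inequality then gives
\[
|\hat p(\zeta+\mathrm i\eta)|\le\exp\big(-c\zeta^4+C(\eta^4+h^4)\big).
\]
We shift the contour by $\eta=C(n+1)^{-1/4}\operatorname{sgn}x$ and use $nh^4\le T/\theta$. This proves the first bound.

The symbol $\hat q(\zeta)=\exp(-\theta(\zeta^4-h^2\zeta^2))$ of $e^{\tau\A}$ satisfies the same estimate, and $|\hat p-\hat q|\le C(|\zeta|+|\eta|+h)^6$ on the shifted contour. There we thus have $|\hat p^n-\hat q^n|\le Cn^{-1/2}e^{-cn\zeta^4}$. The symbols of $\nabla$ and $\partial_x$ differ by at most $C(|\zeta|+|\eta|)^2/h$. The frequencies $|\zeta|>\pi$ contribute an exponentially small amount in $n$ to $q_{t_n}$. As $n^{-1/4}\le Cht^{-1/4}$, the second bound follows for $t=t_n$ and $y=x$. The general case follows from \eqref{q}.
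\end{proof}

\begin{lemma}\label{consist}
Let $u=u^L$ be as in Theorem~\ref{thm1}. Put $\bar u^n_j=h^{-1}\int_{x_j}^{x_{j+1}}u(t_n,x)\,dx$ and $\rho^n=\bar u^n-\Phi^n(\bar u)$. Then $\|\rho^n_j\|_p\le Ch^{1/2}$ for all $p\ge2$, $t_n\le T$, and $j\in\Z$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{consist}]
By \eqref{holder} we may replace $\bar u^n_j$ with $u(t_n,x_j)$ and compare \eqref{mild} with \eqref{duhamel} term by term. For the initial terms we may assume $n\ge1$. Both kernels have total mass one, so we can subtract $u_0(x_j)$. Lemma~\ref{kernel} then bounds the difference by $C(h^{1/2}+ht_n^{-1/8})\le Ch^{1/2}$.

For $t\in(t_l,t_{l+1}]$ and $y\in(x_i-h,x_i]$ put $\mathcal E_t(y)=\nabla p_l(x_i)-\partial_xq_t(y)$. We use the second bound of Lemma~\ref{kernel} for $t>\tau$, and we estimate the two kernels separately for $t\le\tau$. This gives
\[
\int_0^T\|\mathcal E_t\|_{L^1}\,dt\le Ch,\qquad\int_0^T\|\mathcal E_t\|_{L^2}^2\,dt\le C\tau^{1/4}+Ch^2\int_\tau^\infty t^{-5/4}\,dt\le Ch,
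\]
and the same bounds hold for the periodizations. The second estimate, with $\nabla=D^-$, shows that the noise terms differ by at most $Ch^{1/2}$ in $L^p(\P)$.

For the nonlinear terms note that $|f_h(v)-v^2/2|\le hv^4$. Hence \eqref{sup} and \eqref{holder} give $\|f_h(\bar u^l_i)-u(s,y)^2/2\|_p\le Ch^{1/2}$ for $(s,y)\in[t_l,t_{l+1})\times[x_i,x_{i+1})$. Together with the first estimate for $\mathcal E$, with $\nabla=D^0$, this proves the lemma.
\end{proof}

\subsection{Strong convergence}

\begin{proof}[Proof of Theorem~\ref{thm1}(iii)]
By translation invariance it suffices to consider $j=0$. Let $d=U-\bar u+\rho$. Then
\begin{equation}\label{d}
d^n=-\tau\sum_{l<n}P^{n-1-l}D^0\big(f_h(U^l)-f_h(\bar u^l)\big).
\end{equation}
Let $n_T=\lfloor T/\tau\rfloor$ and $\mathcal C_n=\{j\in\Z\colon|j|\le2(n_T-n)\}$. For $j\in\mathcal C_n$, the right-hand side of \eqref{d} involves at time $l$ only sites in $\mathcal C_l$. Let $n_*$ be the first $n\le n_T$ such that $|d^n_j|+|\rho^n_j|>2$ for some $j\in\mathcal C_n$, and put $n_*=n_T$ if there is no such $n$. For $l<n_*$ and $i\in\mathcal C_l$,
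\[
|f_h(U^l_i)-f_h(\bar u^l_i)|\le\big(|\bar u^l_i|+1\big)\big(|d^l_i|+|\rho^l_i|\big).
\]

For $t\in[t_n,t_{n+1})$ and $n\le n_*$, let $y_k(t)$ be the maximum of $|d^n_j|$ over all $j\in\mathcal C_n$ with $x_j\in[k,k+1)$. In all other cases let $y_k(t)=0$. By Jensen's inequality, $h\sum_{x_i\in[k,k+1)}(\bar u^l_i)^2\le A_k(u)^2$. By Lemma~\ref{kernel}, the kernel $D^0p_{n-1-l}$ satisfies the discrete version of the $L^2$-bound in \eqref{qloc} with $t=t_{n-l}$. Also $t-s\le2t_{n-l}$ for $t<t_{n+1}$ and $s\ge t_l$. Hence \eqref{d} and the Cauchy--Schwarz inequality give \eqref{volterra} with $m=1$, $A_k=A_k(u)+1$, and
\[
b_k=C\sum_{k'\in\Z}e^{-|k-k'|}\Big(\tau h\sum_{l<n_T}\ \sum_{x_i\in[k',k'+1)}\big(|\bar u^l_i|+1\big)^2|\rho^l_i|^2\Big)^{1/2}.
\]
Here we used that $t^{-3/8}$ is square integrable. Lemma~\ref{consist} and \eqref{sup} yield $\|b_k\|_p\le Ch^{1/2}$ for every $p$.

We apply Lemmas~\ref{gronwall} and~\ref{moments} with $\vartheta_k=\frac1{24}\log(1+|k|)$. They provide a random variable $\Xi$ with $\|\Xi\|_p\le Ch^{1/2}$ for every $p$ and
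\[
|d^n_j|\le(1+|x_j|)^{1/12}\,\Xi\qquad\text{for all }n\le n_*,\ j\in\mathcal C_n .
\]
For these indices $|x_j|\le Ch^{-3}$, and therefore $|d^n_j|\le C_4h^{-1/4}\,\Xi$ with a constant $C_4$.

Let $\Omega_h$ be the event that $C_4h^{-1/4}\,\Xi\le1$ and that $|\rho^n_j|\le1$ for all $n\le n_T$ and $j\in\mathcal C_n$. There are at most $Ch^{-8}$ such pairs $(n,j)$. By Markov's inequality, $\P(\Omega_h^c)$ is smaller than a constant times any power of $h$. On $\Omega_h$ the threshold $2$ is not exceeded at time $n_*$. Hence $n_*=n_T$, and $|U^n_0-\bar u^n_0|\le\Xi+|\rho^n_0|$ for all $n\le n_T$.

Finally, $f_h\le h^{-1}$, so \eqref{duhamel} and Lemma~\ref{kernel} give $\|U^n_0\|_{2p}\le Ch^{-1}$. By H\"older's inequality, $\Omega_h^c$ contributes at most $Ch^{1/2}$ to the error. Together with \eqref{holder} this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(iv)]
Let $q^0_t$ be the kernel of $e^{-t\partial_x^4}$. The function $(s,y)\mapsto\partial_xq^0_s(-y)$ is not constant on $(0,\theta)\times(0,1)$. So there is a smooth function $\phi$, compactly supported in this rectangle, with
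\[
\iint\phi=0,\qquad\iint\phi^2=1,\qquad\gamma:=\iint\phi(s,y)\,\partial_xq^0_s(-y)\,ds\,dy>0 .
\]
Let $\eta$ be the Wiener integral of $h^{-5/2}\phi\big((t_n-s)/h^4,(y-x_j)/h\big)$ with respect to $W^L$. It is standard normal. It is independent of the family $(w^l_i)_{l,i}$, and it is independent of the noise up to time $t_{n-1}$.

Restart \eqref{mild} at time $t_{n-1}$. The first term is orthogonal to $\eta$, and the nonlinear term has $L^2(\P)$-norm at most $C\tau^{3/4}$. By \eqref{q} and the convergence $h^2\partial_xq_{h^4s}(hy)\to\partial_xq^0_s(y)$, we obtain
\[
\E[u^L(t_n,x_j)\,\eta]=\sigma h^{1/2}(\gamma+o(1))\qquad\text{as }h\to0,
\]
uniformly in $L$, $n$, and $j$. If $Y$ is square integrable, then $\E[Y\eta]=0$, and the Cauchy--Schwarz inequality gives the claim. Otherwise the error is infinite.
\end{proof}

\subsection{Stationary solutions}

\begin{proof}[Proof of Theorem~\ref{thm2}(i)]
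Write $u=u^L$ and define
\[
H(t)=q_t*H_0-\frac12\int_0^tq_{t-s}*u(s)^2\,ds+Z[1](t).
\]
Then $H_x=u$. Taking spatial averages and expectations gives
\begin{equation}\label{speed}
\frac1{2L}\int_0^T\!\!\int_{\T_L}\E u^2=\frac1L\int_{\T_L}\big(H_0-\E H(T)\big).
\end{equation}
Fix a smooth function $\chi$ with $\chi(0)=1$ that vanishes on $[1,\infty)$. Put
\[
g=H-Z[\chi],\qquad z=\partial_xZ[\chi],\qquad f=-Z[\chi'].
\]
By \eqref{Zchi}, the field $g$ solves the equation in Proposition~\ref{barrier}, and $g(0)=H_0$.

We construct the barrier. For $n\in\N_0$ let $V_n(y)$ be the supremum of $C_*(1+|z|+|f|)^{36}$ over $[n,n+1]\times[y-1,y+1]$. Define
\[
\beta_0=C_*(1+\|u_0\|_\infty^2)+\|H_0\|_\infty,\qquad\beta_{n+1}(x)=\sup_{y\in\R}\big(\beta_n(y)+V_n(y)-|x-y|\big).
\]
These functions are periodic and $1$-Lipschitz, and $\beta_{n+1}-\beta_n\ge V_n$. Let $\beta$ be their linear interpolation in time, convolved in space with $\max\{1-|x|,0\}$. Then $\beta$ satisfies the hypotheses of Proposition~\ref{barrier}. Hence $g\ge-\beta$, and $\E H(T,x)=\E g(T,x)\ge-\E\beta(T,x)$.

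Let $\bar V_n(j)=\sup_{I_j}V_n$. These variables have uniformly bounded fourth moments by Lemma~\ref{conv}(i). The field $\bar V_n(\cdot)$ depends only on the noise during the time interval $(n-1,n+1]$. We unfold the recursion for $\beta_n$ and round each position down to an integer, which changes each jump by at most one. Lemma~\ref{greedy} then gives $\E\beta_n(x)\le\beta_0+Cn$. Thus $\E\beta(T,x)\le\beta_0+C(1+T)$, and \eqref{speed} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}(ii)]
For $n\in\N$ let $u^n$ be the solution on $\T_n$ with initial value zero. Let $\tau_n$ be independent of the noise and uniformly distributed on $[0,n]$, and put $\tilde u^n(t)=u^n(\tau_n+t)$. Then $\tilde u^n$ is a solution driven by the time-shifted noise. Its law is invariant under spatial translations. Since the spatial mean is conserved, part (i) gives
\begin{equation}\label{L2}
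\E\,\tilde u^n(t,x)=0,\qquad\E\,\tilde u^n(t,x)^2\le C\qquad\text{for }0\le t\le n .
\end{equation}

Fix $T$. For large $R\in\{1,2,4,\dots\}$ we apply Proposition~\ref{local} with $K=R^{1/32}$. By \eqref{L2} and Markov's inequality, $\int_{\T_n}\Theta^{-3/2}\tilde u^n(0)^2\le R^{9/8}$ with probability at least $1-CR^{-1/8}$. In that case $J\le3R^{9/8}\le cR^2$. We sum the exceptional probabilities over all dyadic $R\ge R_0$. With probability at least $1-CR_0^{-1/8}$ we obtain
\[
A_k(\tilde u^n)^2\le C\max\{R_0,|k|\}^{9/8}\qquad\text{for all }k\in\Z .
\]
Hence for every $T$ the random variables
\begin{equation}\label{tight}
\sup\nolimits_k(1+|k|)^{-9/16}A_k(\tilde u^n),\qquad n\in\N,
\end{equation}
are tight. On $[1,T]\times\R$, the local H\"older norms of the first two terms in \eqref{mild}, with a small exponent, are controlled by \eqref{tight} and \eqref{q}. Those of the third term are controlled by Lemma~\ref{conv}(i). So the fields $\hat u^n=\tilde u^n(1+\cdot)$ are tight in $C([0,\infty)\times\R)$.

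Let $\hat W^n$ be the noise $W$ shifted in time by $\tau_n+1$, and let $\hat O^n$ be its stochastic convolution on $\R$. The law of $(\hat W^n,\hat O^n)$ does not depend on $n$. By Lemma~\ref{conv}(ii), the field $\hat u^n$ satisfies \eqref{mild} with $\hat O^n$ in place of $O^n$, up to an error that tends to zero locally uniformly in probability. We pass to a subsequence along which $(\hat u^n,\hat W^n,\hat O^n)$ converges in law, jointly with the variables \eqref{tight} for all $T\in\N$. Denote the limit by $(u,W,O^\infty)$.

The bounds \eqref{tight} justify the passage to the limit in \eqref{mild}. They also show that $u$ is tempered, because $9/16<3/5$. The increments of the noise after time $t$ are independent of the history of $(u,W)$ up to time $t$, since this holds before the limit. So $u$ is a solution on $\R$.

Invariance under spatial translations passes to the limit. The laws of $\hat u^n$ and $\hat u^n(t+\cdot)$ differ by at most $t/n$ in total variation, so $u$ is stationary in time. The moment statements follow from \eqref{L2}, Fatou's lemma, and uniform integrability.
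\end{proof}

\end{document}
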